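\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\newenvironment{proofclaim}
 {\begin{proof}[Proof of the claim]\renewcommand{\qedsymbol}{$\lozenge$}}{\end{proof}}
\DeclareMathOperator\tw{tw}
\let\leq\leqslant
\let\geq\geqslant
\newcommand{\defin}[1]{\emph{#1}}
\setenumerate{label=\textup{(\roman*)},noitemsep}

\title[Optimal clustered colorings of graphs excluding a minor]{Optimal clustered colorings of planar graphs and of graphs excluding a minor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the optimal order of magnitude of the clique size $c$ in blow-up theorems of the form $G\subseteq H\boxtimes K_c$ with $H$ a $k$-colorable graph. Equivalently, we minimize the size of the monochromatic components in a $k$-coloring of $G$.

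First, we show that every $n$-vertex planar graph has a $3$-coloring whose monochromatic components have $O(n^{1/3})$ vertices. This matches a lower bound of Kleinberg, Motwani, Raghavan, and Venkatasubramanian (1997), and improves on the $O(n^{4/9})$ bound of Dujmović, Morin, Norin, and Wood (2025). The result holds on every fixed surface.

Second, we show that for all fixed $k\geq 1$ and $t\geq k+4$, the optimal bound for $k$-colorings of $K_t$-minor-free graphs is $\Theta(n^{1/\alpha_k})$, where $\alpha_k=\frac{2k}{3}+\frac29\big(1-(-\frac12)^k\big)$. For every $k\geq 3$, this lies strictly between the upper and lower bounds of Linial, Matoušek, Sheffet, and Tardos (2008).
\end{abstract}

\maketitle

\section{Introduction}

A blow-up structure theorem says that every graph $G$ in some class is contained in $H\boxtimes K_c$, where $H$ is a much simpler graph than $G$. If $G$ excludes a fixed planar graph as a minor, then $c$ can be taken constant and the treewidth of $H$ can be bounded in terms of the treedepth of the excluded graph~\cite{gridrevisited}. Claus, Joret, and Rambaud~\cite{CJR} obtained strong explicit bounds when the excluded graph is a tree or an apex-tree, and asked for the optimal clique sizes.

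This paper is about the optimal clique size when the excluded graph is not planar. We measure the simplicity of $H$ by its chromatic number. A graph is contained in $H\boxtimes K_c$ for some $k$-colorable graph $H$ exactly when it has a $k$-coloring with \defin{clustering} $c$, that is, one in which every monochromatic component has at most $c$ vertices. With few colors, $c$ has to grow with the number of vertices, and the problem is to find out how fast. The basic result is the following.

\begin{theorem}[Linial, Matoušek, Sheffet, Tardos~\cite{LMST}]\label{thm:LMST}
For all fixed $k\geq 2$ and $t$, every $n$-vertex $K_t$-minor-free graph has a $k$-coloring with clustering $O(n^{2/(k+1)})$. If $t\geq k+3$, then clustering $\Omega(n^{2/(2k-1)})$ is sometimes necessary.
\end{theorem}

For $k=2$ both exponents equal $2/3$, and the lower bound is attained by planar graphs~\cite{LMST}. Since planar graphs are properly $4$-colorable, the only remaining case for them is $k=3$. Here, Kleinberg, Motwani, Raghavan, and Venkatasubramanian~\cite{KMRV} constructed planar graphs that require clustering $\Omega(n^{1/3})$. The upper bound of $O(n^{1/2})$ given by Theorem~\ref{thm:LMST} was improved only recently:

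\begin{theorem}[Dujmović, Morin, Norin, Wood~\cite{DMNW}]\label{thm:DMNW}
Every $n$-vertex planar graph has a $3$-coloring with clustering $O(n^{4/9})$.
\end{theorem}

Our first result closes this gap.

\begin{theorem}\label{thm:planar}
For every fixed $t$, every $n$-vertex $K_{3,t}$-minor-free graph has a $3$-coloring with clustering $O(n^{1/3})$. In particular, every $n$-vertex planar graph is contained in $H\boxtimes K_{O(n^{1/3})}$ for some $3$-colorable graph $H$.
\end{theorem}

By the construction in~\cite{KMRV}, this is optimal up to a constant factor for every $t\geq 3$. Graphs of Euler genus $g$ are $K_{3,2g+3}$-minor-free, so the optimal bound is $\Theta(n^{1/3})$ on every fixed surface.

We then consider an arbitrary excluded minor and an arbitrary number of colors. For large $k$, the two exponents in Theorem~\ref{thm:LMST} differ by a factor close to $2$. It turns out that neither is the right one. Define
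\begin{equation}\label{eq:alpha}
\alpha_0:=0,\qquad \alpha_1:=1,\qquad \alpha_{k+1}:=1+\frac{\alpha_k+\alpha_{k-1}}{2}\quad(k\geq 1),
\end{equation}
so that $\alpha_k=\frac{2k}{3}+\frac29\big(1-(-\frac12)^k\big)$.

\begin{theorem}\label{thm:minor}
Let $k$ and $t$ be fixed positive integers.
\begin{enumerate}
\item Every $n$-vertex $K_t$-minor-free graph has a $k$-coloring with clustering $O(n^{1/\alpha_k})$.
\item For every $n$, there is an $n$-vertex $K_{k+4}$-minor-free graph all of whose $k$-colorings have a monochromatic component with $\Omega(n^{1/\alpha_k})$ vertices.
\end{enumerate}
\end{theorem}

Thus the optimal exponent is asymptotic to $\frac{3}{2k}$. The first few values are:
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{l|ccccc}
k&2&3&4&5&6\\\hline
\text{upper bound in Theorem~\ref{thm:LMST}}&2/3&1/2&2/5&1/3&2/7\\
\text{optimal exponent }1/\alpha_k&2/3&4/9&8/23&16/57&32/135\\
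\text{lower bound in Theorem~\ref{thm:LMST}}&2/3&2/5&2/7&2/9&2/11
\end{array}
\]
Three-colorings of graphs excluding a fixed minor were recently studied by Dujmović, Houdrouge, and Morin~\cite{DHM}, and we do not claim the case $k=3$ of the upper bound as new. Our contributions in Theorem~\ref{thm:minor} are the upper bound for $k\geq 4$ and the lower bound for $k\geq 3$. In particular, the exponent $4/9$ of Theorem~\ref{thm:DMNW} is not optimal for planar graphs, but it is optimal for $K_7$-minor-free graphs.

Several ingredients of the proofs come from earlier work. The proof of Theorem~\ref{thm:planar} cuts a breadth-first layering into bands of bounded treewidth, following Baker~\cite{Baker}. This approach was used for clustered $3$-colorings of graphs of bounded degree in~\cite{DEMWW}. The upper bound in Theorem~\ref{thm:minor} takes separators inside separators, as in~\cite{LMST}. It builds on the insight of~\cite{DMNW} that a minimal separator has much smaller treewidth than its size suggests; see also~\cite{HW} for arguments in this spirit. The lower bound combines grids and dominant vertices, as do the constructions in~\cite{LMST}.

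Section~\ref{sec:prelim} collects the definitions and the known results that we use. Theorem~\ref{thm:planar} is proved in Section~\ref{sec:planar}, and Theorem~\ref{thm:minor} in Section~\ref{sec:minor}. Section~\ref{sec:open} lists some remaining questions.

\section{Preliminaries}\label{sec:prelim}

All graphs are finite, simple, and undirected. For $S\subseteq V(G)$, we write $N(S)$ for the set of vertices outside $S$ with a neighbor in $S$. We call $S$ \defin{connected} if $G[S]$ is connected, and we identify components with their vertex sets. Minors, tree-decompositions, and the treewidth $\tw(G)$ are defined as usual.

A \defin{$k$-coloring} assigns one of $k$ colors to each vertex, and need not be proper. Only the graph with no vertices has a $0$-coloring. A \defin{monochromatic component} is a component of the subgraph induced by a color class. The graph $H\boxtimes K_c$ is obtained from $H$ by replacing each vertex with a clique of size $c$ and each edge with a complete bipartite graph. A proper $k$-coloring of $H$ gives a $k$-coloring of $H\boxtimes K_c$ with clustering $c$. Conversely, contracting the monochromatic components of a $k$-coloring of $G$ with clustering $c$ gives a $k$-colorable graph $H$ such that $G$ is contained in $H\boxtimes K_c$.

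Since $K_{3,t}$ can be made planar by deleting one vertex, we have the following special case of a theorem of Eppstein.

\begin{theorem}[Eppstein~\cite{Eppstein}]\label{thm:eppstein}
The treewidth of a connected $K_{3,t}$-minor-free graph is bounded by a function of $t$ and its radius.
\end{theorem}

The next lemma is standard; see for instance~\cite{gridrevisited} for a variant.

\begin{lemma}\label{lem:weights}
Let $H$ be a graph with $\tw(H)<w$, and let $\mu$ be a nonnegative weight function on $V(H)$ of total weight $m$. Then there is a set $Y\subseteq V(H)$ with $|Y|\leq 2wm$ such that every component $C$ of $H-Y$ satisfies $\mu(C)\leq 1$ and $|N(C)|\leq 2w$. If $m\leq 1$, we may take $Y=\emptyset$.
\end{lemma}

\begin{proof}
Take a tree-decomposition with bags of size at most $w$, and root its tree $T$. Charge the weight of each vertex to the topmost node whose bag contains it. While the remaining tree has total charge more than $1$, select a lowest node whose remaining subtree has charge more than $1$, and discard that subtree. At most $m$ nodes are selected, and none if $m\leq 1$. Every component of $T$ minus the selected nodes has charge at most $1$.

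Now also select the lowest common ancestor of every pair of selected nodes. This at most doubles their number, and afterwards every component of $T$ minus the selected nodes is adjacent to at most two selected nodes. Let $Y$ be the union of the selected bags. For a component $C$ of $H-Y$, the nodes whose bags meet $C$ lie in a single such component of $T$. Hence $\mu(C)\leq 1$, and $N(C)$ is covered by two bags.
\end{proof}

An \defin{$r$-wall} is a subdivision of the usual $r\times r$ hexagonal (brick) grid. Its \defin{faces} are those of its standard plane drawing, including the outer face. In Section~\ref{sec:minor} we use the linear grid theorem and a weak form of the Flat Wall Theorem.

\begin{theorem}[Demaine and Hajiaghayi~\cite{DH}]\label{thm:grid}
For every fixed $t$, every $K_t$-minor-free graph with no $g\times g$ grid minor has treewidth $O(g)$.
\end{theorem}

\begin{theorem}[Robertson and Seymour~\cite{RS13}, see also~\cite{KTW}]\label{thm:flat}
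For every $t$ there is an integer $a$ such that for every $r$ there is an integer $R$ with the following property. If $W$ is an $R$-wall in a $K_t$-minor-free graph $G$, then there are a set $A\subseteq V(G)$ with $|A|\leq a$ and an $r$-wall $W'\subseteq W-A$ such that every path of $G-A$ with both ends in $W'$ and no internal vertex in $W'$ has its ends on a common face of $W'$.
\end{theorem}

The cited theorem provides a wall that is flat in $G-A$, and the condition on paths is the only consequence of flatness that we need. It is important that $a$ does not depend on $r$.

\section{Excluding $K_{3,t}$}\label{sec:planar}

This section proves Theorem~\ref{thm:planar}. Fix $t$. By Theorem~\ref{thm:eppstein}, there is a positive integer $w$ such that every $K_{3,t}$-minor-free graph of radius at most $21$ has treewidth less than $w$. Let $\gamma:=100w^2$. Let $G$ be an $n$-vertex $K_{3,t}$-minor-free graph, which we may assume is connected, and let $c:=\lceil n^{1/3}\rceil$. We will find a $3$-coloring with clustering $\gamma^2tc$.

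Here is the idea. A set $B$ of $O(c^2)$ vertices cuts every thin band of layers into components of size at most $c$. A set $X$ of $O(c)$ vertices cuts the bands into regions containing $O(c)$ vertices of $B$ each. We give color $1$ to $X$. In each band we use one of the colors $2,3$ on $B$ and the other outside $B$, and we exchange their roles from one band to the next. Consecutive bands are kept apart by small buffers of color $1$. Such buffers cannot be placed next to $X$, but the absence of a $K_{3,t}$ minor will imply that each region misses only boundedly many buffers that matter.

Fix a vertex of $G$, and let $L_i$ be the set of vertices at distance $i$ from it. Write $L[p,q]:=\bigcup_{p\leq i\leq q}L_i$, where $q=\infty$ is allowed. For $j\geq 0$, a \defin{$j$-branch} is a component of $G[L[5j,\infty]]$. Every $j$-branch meets $L_{5j}$, and the branches form a rooted tree under inclusion. The \defin{grandchildren} of a $j$-branch are the $(j+2)$-branches contained in it.

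Given a set $X\subseteq V(G)$, a branch is \defin{occupied} if it meets $X$. For $i\geq 1$, let $D_i$ be the union of the occupied $(i+1)$-branches. Thus $D_i\subseteq L[5i+5,\infty]$.

\begin{lemma}\label{lem:XB}
There are disjoint sets $X,B\subseteq V(G)$ with $|X|\leq\gamma c$ that satisfy the following.
\begin{enumerate}
\item For every $j\geq 0$, every connected subset of $L[5j,5j+14]\setminus(X\cup B)$ has at most $c$ vertices.
\item Let $i\geq 1$, and let $M$ be a connected subset of $L[5i-5,\infty]\setminus X$ such that $M\cap D_i\subseteq L[0,5i+14]\setminus B$. Then
\begin{enumerate}[label=\textup{(\alph*)}]
\item $|M\cap B|\leq\gamma c$;
\item $M$ has at most $\gamma$ neighbors in $X\cap L[5i+1,5i+4]$; and
\item at most $\gamma$ occupied $(i+1)$-branches meet $M\cup N(M)$.
\end{enumerate}
\end{enumerate}
\end{lemma}

We first derive the theorem from this lemma.

\begin{proof}[Proof of Theorem~\ref{thm:planar}, assuming Lemma~\ref{lem:XB}]
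Let $X$ and $B$ be given by the lemma. For $i\geq 1$, an \defin{$i$-piece} is a component of the subgraph induced by $L[5i+2,5i+3]\setminus(X\cup B)$. Every piece has at most $c$ vertices, and no edge joins two distinct pieces.

Give color $1$ to $X$ and to every piece that has no neighbor in $X$. A monochromatic component of color $1$ is either a piece or a subset of $X$, so it has at most $\gamma c$ vertices.

Let $G^*$ be obtained from $G$ by deleting the vertices of color $1$ and all edges with both ends in $B$. For $i\geq 1$ let $T_i:=L[0,5i]$, which is a connected set in $G$. A \defin{$T_i$--$D_i$ path} has one end in $T_i$, the other in $D_i$, and no internal vertex in $T_i\cup D_i$. Every such path in $G^*$ has an edge between $L_{5i+2}$ and $L_{5i+3}$. One end of this edge is not in $B$, so the path meets an $i$-piece contained in $G^*$.

We may therefore choose an inclusion-wise minimal family $\mathcal S_i$ of $i$-pieces contained in $G^*$ whose union $S_i$ meets every $T_i$--$D_i$ path of $G^*$. Let $F_i$ consist of $S_i$ and all vertices in components of $G^*-S_i$ that meet $D_i$. Then
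\begin{equation}\label{eq:F}
D_i\cap V(G^*)\subseteq F_i\qquad\text{and}\qquad T_i\cap F_i=\emptyset.
\end{equation}
Moreover, if an edge of $G^*$ has exactly one end in $F_i$, then that end is in $S_i$.

By minimality, for every $Q\in\mathcal S_i$ there is a $T_i$--$D_i$ path $P_Q$ in $G^*$ that meets $Q$ and no other member of $\mathcal S_i$. Orient it from $T_i$ to $D_i$. Its \defin{head} is the part before its first vertex in $Q$, and its \defin{tail} is the part after its last vertex in $Q$. Both are nonempty paths of $G^*-S_i$. The tail is contained in $F_i$, and the head is disjoint from $F_i$.

It follows that every vertex of $F_{i+1}$ is joined to $D_{i+1}$ by a path inside $F_{i+1}$. By~\eqref{eq:F}, this path lies in $L[5i+6,\infty]$. So every vertex of $F_{i+1}$ lies in an occupied $(i+1)$-branch, together with all its neighbors in $G$. That is,
\begin{equation}\label{eq:nested}
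F_{i+1}\cup N(F_{i+1})\subseteq D_i\qquad(i\geq 1).
\end{equation}
Letting $F_0:=V(G^*)$, we deduce that $F_0\supseteq F_1\supseteq F_2\supseteq\cdots$. The \defin{level} $\ell(v)$ of $v\in V(G^*)$ is the largest $i$ such that $v\in F_i$. Let
\[
h(v):=\begin{cases}\ell(v)+1&\text{if }v\in B,\\ \ell(v)&\text{otherwise.}\end{cases}
\]
Give $v$ color $2$ if $h(v)$ is even, and color $3$ if $h(v)$ is odd. This completes the coloring.

\begin{claim}\label{cl:edge}
Let $uv$ be an edge of $G$ whose ends both have color $2$ or both have color $3$. Then $h(u)=h(v)$. If moreover $u\in B$ and $v\notin B$, then $v\in S_{h(v)}$.
\end{claim}

\begin{proofclaim}
By~\eqref{eq:F} and~\eqref{eq:nested}, the levels of $u$ and $v$ differ by at most $1$. If both or neither of $u,v$ are in $B$, then their levels have the same parity, and so are equal.

Suppose that $u\in B$ and $v\notin B$. Then their levels are $i-1$ and $i$ in some order, for some $i\geq 1$. Thus $uv$ is an edge of $G^*$ with exactly one end in $F_i$, and that end is in $S_i$. As $S_i\cap B=\emptyset$, that end is $v$. Hence $h(u)=h(v)=i$.
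\end{proofclaim}

\begin{claim}\label{cl:bulk}
Let $P\subseteq V(G^*)\setminus B$ be a connected set whose vertices all have the same level, and let $j\geq 0$ be smallest such that $P$ meets $T_{j+1}$. Then $P\subseteq L[5j,5j+11]$ and $|P|\leq c$.
\end{claim}

\begin{proofclaim}
The choice of $j$ gives $P\subseteq L[5j,\infty]$. If $P\not\subseteq L[5j,5j+11]$, then $P$ contains a vertex $v\in L_{5j+12}$. This vertex lies in a $(j+2)$-piece. The piece does not have color $1$, so it has a neighbor in $X$, and this neighbor is in $L[5j+11,\infty]$. Hence the $(j+2)$-branch containing $v$ is occupied, that is, $v\in D_{j+1}$. By~\eqref{eq:F}, the set $P$ has a vertex in $F_{j+1}$ and a vertex outside $F_{j+1}$, a contradiction. The bound on $|P|$ now follows from Lemma~\ref{lem:XB}(i).
\end{proofclaim}

Let $M$ be a monochromatic component of $G$ of color $2$ or $3$. By Claim~\ref{cl:edge}, $h$ takes a single value $i$ on $M$. If $M\cap B=\emptyset$, then $|M|\leq c$ by Claim~\ref{cl:bulk}. So assume that $M$ meets $B$. Then $i\geq 1$, the vertices of $M\cap B$ have level $i-1$, and those of $M\setminus B$ have level $i$.

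Let $\mathcal Q$ be the set of members of $\mathcal S_i$ contained in $M$. Consider a component $P$ of $G[M\setminus B]$. It has a neighbor in $M\cap B$, so it meets $S_i$ by Claim~\ref{cl:edge}. All vertices of $S_i$ have level $i$, since $S_i\subseteq F_i\cap T_{i+1}$. Hence $P$ contains a member of $\mathcal Q$. Claim~\ref{cl:bulk} applies to $P$ with some $j\leq i$, and we obtain
\begin{equation}\label{eq:M}
M\setminus B\subseteq L[0,5i+11]\qquad\text{and}\qquad |M\setminus B|\leq c\,|\mathcal Q|.
\end{equation}

Let $M^+$ be obtained from $M$ by adding, for each $Q\in\mathcal Q$, the tail of $P_Q$ without its last vertex. Then $M^+$ is connected, and $M^+\subseteq F_{i-1}\subseteq L[5i-5,\infty]\setminus X$. Also, $M^+\cap D_i=M\cap D_i$. This set avoids $B$ by~\eqref{eq:F}, because the vertices of $M\cap B$ have level $i-1$. By~\eqref{eq:M}, it is therefore contained in $L[0,5i+11]\setminus B$. Thus Lemma~\ref{lem:XB}(ii) applies to $M^+$. In particular, $|M\cap B|\leq\gamma c$.

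It remains to bound $|\mathcal Q|$. Each $Q\in\mathcal Q$ has a neighbor $x_Q\in X$, which lies in $L[5i+1,5i+4]$. Let $U_Q$ be the occupied $(i+1)$-branch in which $P_Q$ ends. By (b) and (c) of Lemma~\ref{lem:XB}(ii), the pair $(x_Q,U_Q)$ takes at most $\gamma^2$ values.

Suppose that $t$ pieces $Q_1,\dots,Q_t\in\mathcal Q$ give the same pair $(x,U)$. Let $A$ be the union of $T_i$ and the heads of $P_{Q_1},\dots,P_{Q_t}$, and let $A'$ be the union of $U$ and their tails. Both sets are connected in $G$. They are disjoint, because $A'\subseteq F_i\cup D_i$ while $A$ avoids $F_i\cup D_i$. Both avoid $S_i$. Both also avoid $x$, since $x\notin V(G^*)\cup T_i\cup D_i$. Each of $Q_1,\dots,Q_t$ has a neighbor in each of $A$, $A'$, and $\{x\}$. So $G$ has a $K_{3,t}$ minor, a contradiction.

Therefore $|\mathcal Q|\leq\gamma^2(t-1)$, and $|M|\leq\gamma c+\gamma^2(t-1)c\leq\gamma^2tc$.
\end{proof}

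We now construct the sets $X$ and $B$. The branches are cut starting from the leaves of their tree. Each cut has to take the earlier cuts into account, and we give those a small enough weight to keep the total size under control.

\begin{proof}[Proof of Lemma~\ref{lem:XB}]
For a $j$-branch $U$, let $H_U$ be obtained from $G[U]$ by contracting each $(j+4)$-branch contained in $U$ to a single vertex. Then $\tw(H_U)<w$. Indeed, if $j=0$ then $H_U$ is a minor of $G$ of radius at most $20$. If $j\geq 1$, then adding the vertex obtained by contracting $L[0,5j-1]$ gives a minor of $G$ of radius at most $21$.

For the same reason, $G[L[5j,5j+14]]$ has treewidth less than $w$ for every $j\geq 0$. Apply Lemma~\ref{lem:weights} to each of these graphs with all weights equal to $1/c$, and let $B_0$ be the union of the resulting sets. Every vertex belongs to at most three of these graphs, so
\[
|B_0|\leq 6wn/c\leq 6wc^2.
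\]

Start with $X:=\emptyset$ and $B_1:=\emptyset$, and process all $j$-branches in order of decreasing $j$. A $j$-branch $U$ is processed as follows, where `occupied' refers to the current set $X$.
\begin{itemize}
\item Let $B_U$ be the set of vertices of $B_0\cap U$ that lie in no occupied grandchild of $U$.
\item Let $R_U$ consist of the vertices of $X\cap U$ that lie in no grandchild of $U$, together with one vertex from each occupied grandchild of $U$.
\item Put weight $1/c$ on each vertex of $B_U$, and an additional weight $1/(16w)$ on each vertex of $R_U$. Transfer these weights to $H_U$ by summing over the contracted sets, and let $m_U$ be the total weight. Let $Y_U\subseteq V(H_U)$ be given by Lemma~\ref{lem:weights}, with $Y_U=\emptyset$ if $m_U\leq 1$.
\item Consider each $y\in Y_U$. If $y\in L[5j,5j+9]$, add $y$ to $X$. Otherwise, $y$ is a vertex or a contracted subset of a grandchild $U'$ of $U$. In that case add one vertex of $U'\cap L_{5j+10}$ to $X$, and if $y$ is not a contracted branch, add $y$ to $B_1$.
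\end{itemize}
From now on $X$ and $B_1$ denote the final sets. Let $B:=(B_0\cup B_1)\setminus X$. Property (i) holds because $B_0\subseteq X\cup B$.

\begin{claim}\label{cl:size}
Each of $X$ and $B_1$ has at most $96w^2c$ vertices.
\end{claim}

\begin{proofclaim}
Both sets have size at most $s:=\sum_U|Y_U|$. Call a branch $U$ \defin{active} if $Y_U\neq\emptyset$.

First, each vertex $v\in B_0$ lies in $B_U$ for at most two active branches $U$. To see this, let $U_0$ be the deepest active branch containing $v$, if there is one. Once $U_0$ has been processed, it is occupied, and so are all its ancestors. If $U$ is an ancestor of $U_0$ other than $U_0$ and its parent, then the grandchild of $U$ containing $v$ is occupied when $U$ is processed. Hence $v\notin B_U$.

Next, let $\rho_U:=\max(|R_U|-1,0)$ and $f(U):=\max(|X\cap U|-1,0)$. We claim that
\[
\rho_U+\sum_{U'\text{ grandchild of }U}f(U')\leq f(U).
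\]
This is trivial if $X\cap U=\emptyset$. Otherwise, let $q$ be the number of occupied grandchildren of $U$ plus the number of vertices of $X\cap U$ in no grandchild. Then $q\geq\max(|R_U|,1)$ and $q+\sum_{U'}f(U')=|X\cap U|$, which gives the inequality. When we sum it over all branches, the terms $f(U)$ cancel except for those of the $0$-branch and the $1$-branches. Hence $\sum_U\rho_U\leq 2|X|\leq 2s$.

Finally, if $U$ is active then $m_U>1$, so
\[
|Y_U|\leq 2wm_U\leq 4w\Big(m_U-\frac1{16w}\Big)\leq\frac{4w|B_U|}{c}+\frac{\rho_U}{4}.
\]
Summing over the active branches gives $s\leq 8w|B_0|/c+s/2$. Therefore $s\leq 16w|B_0|/c\leq 96w^2c$.
\end{proofclaim}

It remains to prove (ii). Let $i$ and $M$ be as in that statement, and let $U$ be the $(i-1)$-branch containing $M$. Its grandchildren are $(i+1)$-branches, and the sets contracted in $H_U$ lie in $L[5i+15,\infty]$.

The image of $M$ in $H_U$ avoids $Y_U$. Indeed, let $y\in Y_U$. If $y\in L[5i-5,5i+4]$, then $y\in X$. Otherwise, $y$ comes from a grandchild of $U$ that is occupied by construction, and is thus contained in $D_i$. Moreover, $y$ is either a vertex of $X\cup B$ or a contracted subset of $L[5i+15,\infty]$. In all cases, the hypotheses on $M$ show that $y$ is not in its image.

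So the image of $M$ lies in a component $C$ of $H_U-Y_U$. This component has at most $2w$ neighbors in $H_U$. Since its weight is at most $1$, it contains the images of at most $c$ vertices of $B_U$ and at most $16w$ vertices of $R_U$.

For (a), the set $M\cap B$ avoids $D_i$, and so it is contained in $B_U\cup B_1$. By Claim~\ref{cl:size}, $|M\cap B|\leq c+96w^2c\leq\gamma c$.

For (b), let $x\in X\cap L[5i+1,5i+4]$ be a neighbor of $M$. Then $x$ is a vertex of $H_U$ that lies in $C$ or is a neighbor of $C$. Suppose that $x\in C$. Then $x\notin Y_U$, so $x$ was not added to $X$ while processing $U$. It was not added later either: a later branch that meets $U$ is a $j$-branch with $j\leq i-2$, and it only adds vertices of $L[0,5i]$ to $X$. Hence $x\in R_U$. So there are at most $2w+16w\leq\gamma$ choices for $x$.

For (c), let $U'$ be an occupied $(i+1)$-branch meeting $M\cup N(M)$. Then $U'$ is a grandchild of $U$, and its image in $H_U$ is a connected set that contains a vertex or a neighbor of $C$. Distinct grandchildren have disjoint images, so at most $2w$ of these images contain a neighbor of $C$. If the image of $U'$ does not, then it is contained in $C$ and avoids $Y_U$. In this case no vertex of $U'$ was added to $X$ while processing $U$ or later. Thus $U'$ was already occupied when $U$ was processed, and it contains a vertex of $R_U$. So there are at most $2w+16w\leq\gamma$ choices for $U'$.
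\end{proof}

\section{Excluding a complete graph}\label{sec:minor}

We now prove Theorem~\ref{thm:minor}, starting with the upper bound. In this section, implicit constants depend only on $k$ and $t$. A \defin{$c$-separator} of $G$ is a set $S\subseteq V(G)$ such that every component of $G-S$ has at most $c$ vertices. Let $\nu_R(G)$ be the maximum number of pairwise vertex-disjoint $R$-walls in $G$.

The next lemma says that a graph with few disjoint walls has a small $c$-separator, and that a smallest $c$-separator again has few disjoint walls. This allows the lemma to be iterated.

\begin{lemma}\label{lem:separator}
For every $t$ there is an integer $R$ with the following property. Let $G$ be an $n$-vertex $K_t$-minor-free graph, let $c\geq 1$, and let $S$ be a $c$-separator of $G$ of minimum size. Then
\begin{enumerate}
\item $|S|=O\Big(\sqrt{(\nu_R(G)+n/c)\cdot n/c}\,\Big)$, and
\item $\nu_R(G[S])=O(n/c)$.
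\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:minor}(i), assuming Lemma~\ref{lem:separator}]
Let $G$ be an $n$-vertex $K_t$-minor-free graph, and let $c:=\lceil n^{1/\alpha_k}\rceil$. Let $V_1:=V(G)$, and for $i\geq 1$ let $V_{i+1}$ be a minimum $c$-separator of $G[V_i]$. Give color $i$ to $V_i\setminus V_{i+1}$ for each $i<k$, and color $k$ to $V_k$. The monochromatic components in the first $k-1$ colors have at most $c$ vertices, so it suffices to show that $|V_k|=O(c)$.

Let $n_i:=|V_i|$. Since $\nu_R(G)\leq n$, Lemma~\ref{lem:separator}(i) gives $n_2=O(n/\sqrt c)$. For $i\geq 2$, we have $n_i\leq n_{i-1}$, and Lemma~\ref{lem:separator}(ii) gives $\nu_R(G[V_i])=O(n_{i-1}/c)$. Hence, by Lemma~\ref{lem:separator}(i),
\[
n_{i+1}=O\big(\sqrt{n_{i-1}n_i}\,/c\big).
\]
As $\alpha_1=1$ and $\alpha_2=3/2$, it follows from~\eqref{eq:alpha} by induction that $n_i=O(n\,c^{1-\alpha_i})$ for all $i\leq k$. In particular, $n_k=O(c)$.
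\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:separator}]
By a theorem of Mader~\cite{Mader}, there is an integer $d$ such that every $K_t$-minor-free graph $J$ has at most $d|V(J)|$ edges. Let $a$ be given by Theorem~\ref{thm:flat}, and let $\lambda:=d(2a+1)$. Choose $r$ so that every $r$-wall contains two disjoint paths, each with more than $\lambda$ vertices, such that no face meets both. Let $R$ be given by Theorem~\ref{thm:flat} for this $r$, and write $\nu$ for $\nu_R$.

We start with (i). The $g\times g$ grid contains $\Omega(g^2)$ disjoint $R$-walls when $g$ is large. Since walls have maximum degree $3$, so does every graph with a $g\times g$ grid minor. By Theorem~\ref{thm:grid}, every subgraph $J$ of $G$ therefore has treewidth $O(\sqrt{\nu(J)+1})$. Hence $J$ has a set of $O(\sqrt{\nu(J)+1})$ vertices whose removal leaves components with at most $|V(J)|/2$ vertices each.

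Following Lipton and Tarjan~\cite{LT}, start from $G$ and repeatedly remove such a set from a component with more than $c$ vertices. The removed vertices form a $c$-separator. For $j\geq 0$, let $\mathcal J_j$ be the family of components that are split in this process and whose size is in $(2^jc,2^{j+1}c]$. Each split at least halves the size, so the members of $\mathcal J_j$ are pairwise disjoint. Thus $|\mathcal J_j|\leq 2^{-j}n/c$ and $\sum_{J\in\mathcal J_j}\nu(J)\leq\nu(G)$. By the Cauchy--Schwarz inequality,
\[
\sum_{J\in\mathcal J_j}\sqrt{\nu(J)+1}\leq\sqrt{|\mathcal J_j|\,\big(\nu(G)+|\mathcal J_j|\big)}\leq 2^{-j/2}\sqrt{(\nu(G)+n/c)\cdot n/c}.
\]
Summing over $j$ proves (i).

For (ii), let $\mathcal W$ be a largest family of disjoint $R$-walls in $G[S]$. We may assume that $\mathcal W\neq\emptyset$. We build sets $A^*\subseteq V(G)$ and $S^*\subseteq S$, both initially empty. The set $S^*$ will only contain vertices of walls that have already been used. Call a component of $G-(A^*\cup S^*)$ \defin{rich} if it has more than $\lambda$ vertices in $S$.

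As long as some unused wall $W\in\mathcal W$ avoids $A^*$, perform the following step. Let $K$ be the component of $G-(A^*\cup S^*)$ containing $W$. Apply Theorem~\ref{thm:flat} to $W$ in $K$, obtaining $A$ and $W'$. Let $I_1,I_2$ be the vertex sets of two paths in $W'$ as in the choice of $r$. Add $A$ to $A^*$, add $V(W')\setminus(I_1\cup I_2)$ to $S^*$, and declare $W$ used.

After this step, $I_1$ and $I_2$ lie in different components of $G-(A^*\cup S^*)$. Otherwise, a shortest path between them would be a path of $K-A$ with no internal vertex in $W'$, whose ends are not on a common face of $W'$. Both of these components are rich, and the components other than $K$ are unchanged. So each step increases the number of rich components.

Let $p$ be the total number of steps. Each step uses one wall and makes at most $a$ others meet $A^*$, so $p\geq|\mathcal W|/(a+1)$. At the end, $|A^*|\leq ap$ and there are at least $p$ rich components.

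Suppose that $m\geq p/2$ rich components each have more than $\lambda$ neighbors in $A^*$. Contract each of them to a vertex, and keep only these vertices and $A^*$. This gives a minor of $G$ with more than $\lambda m$ edges and at most $m+ap\leq(2a+1)m$ vertices, contradicting the definition of $\lambda$. Hence at least $p/2$ rich components have at most $\lambda$ neighbors in $A^*$.

Let $U$ be one of them. Since $N(U)\subseteq A^*\cup S^*$, we have $|N(U)\setminus S|\leq\lambda<|U\cap S|$. So the set $S':=(S\setminus U)\cup N(U)$ is smaller than $S$. Every component of $G-S'$ is either $U$ or a subset of a component of $G-S$. As $S'$ is not a $c$-separator, it follows that $|U|>c$. Therefore $p/2\leq n/c$, and $|\mathcal W|\leq 2(a+1)n/c$.
\end{proof}

For the lower bound, we prove by induction a stronger statement in which some vertices may be left uncolored. Let $\sigma_0:=0$, and let $\sigma_k:=(\alpha_k-\alpha_{k-1})/2$ for $k\geq 1$. By~\eqref{eq:alpha},
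\begin{equation}\label{eq:sigma}
2\sigma_k+\sigma_{k-1}=1\qquad(k\geq 1),
\end{equation}
and so $0\leq\sigma_k\leq 1/2$ for all $k$.

\begin{lemma}\label{lem:lower}
For all integers $k\geq 0$ and $c\geq 1$, there is a $K_{k+4}$-minor-free graph $G_k$ with $O(c^{\alpha_k})$ vertices that has the following property. If $Z\subseteq V(G_k)$ and $G_k-Z$ has a $k$-coloring with clustering $c$, then $|Z|\geq s_k:=\lceil c^{\sigma_k}\rceil$.
\end{lemma}

\begin{proof}
We fix $c$ and use induction on $k$. For $k=0$, take $G_0:=K_1$. For $k\geq 1$, build $G_k$ from the $2s_k\times 2s_k$ grid as follows.
\begin{itemize}
\item For each vertex $v$ of the grid, add a copy of $G_{k-1}$ and join all its vertices to $v$.
\item If $k\geq 2$, then for each edge $uv$ of the grid, add $\lceil 2c/s_{k-2}\rceil$ copies of $G_{k-2}$ and join all their vertices to both $u$ and $v$.
\end{itemize}

The graph $G_k$ is obtained by clique-sums from a planar graph, copies of $G_{k-1}$ with one dominant vertex added, and copies of $G_{k-2}$ with two dominant vertices added. All of these are $K_{k+4}$-minor-free, and hence so is $G_k$.

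By~\eqref{eq:sigma}, if $k\geq 2$ then the number of vertices added for one edge is
\[
O(c^{1-\sigma_{k-2}+\alpha_{k-2}})=O(c^{2\sigma_{k-1}+\alpha_{k-2}})=O(c^{\alpha_{k-1}}).
\]
Thus $|V(G_k)|=O(s_k^2\,c^{\alpha_{k-1}})=O(c^{\alpha_k})$.

Suppose that $|Z|<s_k$ and that $G_k-Z$ has a $k$-coloring with clustering $c$. For each $z\in Z$, mark one vertex of the grid: $z$ itself if it is in the grid, and otherwise a grid vertex joined to the copy containing $z$. At least $s_k$ rows and at least one column contain no marked vertex. Their union $\Gamma$ is a connected subgraph of the grid with at least $2s_k^2$ vertices. The set $Z$ avoids $\Gamma$ and all the copies added for the vertices and edges of $\Gamma$.

We claim that $\Gamma$ is monochromatic. This is clear if $k=1$. Let $k\geq 2$, and suppose that the ends of an edge $uv$ of $\Gamma$ have different colors. In each copy of $G_{k-2}$ added for $uv$, deleting the vertices with one of these two colors leaves a $(k-2)$-coloring with clustering $c$. By induction, each copy has at least $s_{k-2}$ such vertices, and so there are at least $2c$ in total. Then one of $u,v$ has at least $c$ neighbors of its own color, a contradiction.

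In the same way, for each $v\in V(\Gamma)$, the copy of $G_{k-1}$ added for $v$ has at least $s_{k-1}$ vertices with the color of $v$. So the monochromatic component containing $\Gamma$ has at least $2s_k^2s_{k-1}$ vertices. By~\eqref{eq:sigma} this is at least $2c$, a contradiction.
\end{proof}

To deduce Theorem~\ref{thm:minor}(ii), let $C$ be such that $|V(G_k)|\leq Cc^{\alpha_k}$ for all $c$. We may assume that $n\geq C$. Take $c:=\lfloor(n/C)^{1/\alpha_k}\rfloor$, and add isolated vertices to $G_k$ until it has $n$ vertices. By Lemma~\ref{lem:lower} with $Z=\emptyset$, every $k$-coloring of this graph has a monochromatic component with more than $c$ vertices.

\section{Open questions}\label{sec:open}

The following problems remain.
\begin{enumerate}
\item Theorem~\ref{thm:minor} settles $k$-colorings of $K_t$-minor-free graphs for $t\geq k+4$. For $t\leq k+1$, the clustering is bounded~\cite{DEMW}. What are the optimal exponents when $k\geq 3$ and $t\in\{k+2,k+3\}$? The first cases are $3$-colorings of $K_5$-minor-free and $K_6$-minor-free graphs.
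\item Is the optimal clustering for $k$-colorings of a proper minor-closed class always $\Theta(n^{\beta})$ for some rational $\beta$? If so, how can $\beta$ be read from the excluded minors?
\item We have not tried to optimize the constant in Theorem~\ref{thm:planar}. What is the best constant for planar graphs, and how does it grow with the Euler genus?
\end{enumerate}

\begin{thebibliography}{99}

\bibitem{Baker}
B.~S. Baker.
Approximation algorithms for NP-complete problems on planar graphs.
\emph{J. ACM}, 41(1):153--180, 1994.

\bibitem{CJR}
Q.~Claus, G.~Joret, and C.~Rambaud.
Blow-up structure of graphs excluding a tree or an apex-tree as a minor.
arXiv:2603.16615, 2026.

\bibitem{DH}
E.~D. Demaine and M.~Hajiaghayi.
Linearity of grid minors in treewidth with applications through bidimensionality.
\emph{Combinatorica}, 28(1):19--36, 2008.

\bibitem{DEMWW}
V.~Dujmović, L.~Esperet, P.~Morin, B.~Walczak, and D.~R. Wood.
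Clustered 3-colouring graphs of bounded degree.
\emph{Combin. Probab. Comput.}, 31(1):123--135, 2022.

\bibitem{DEMW}
V.~Dujmović, L.~Esperet, P.~Morin, and D.~R. Wood.
Proof of the clustered Hadwiger conjecture.
In \emph{Proc. 64th FOCS}, 2023.

\bibitem{gridrevisited}
V.~Dujmović, R.~Hickingbotham, J.~Hodor, G.~Joret, H.~La, P.~Micek, P.~Morin, C.~Rambaud, and D.~R. Wood.
The grid-minor theorem revisited.
In \emph{Proc. SODA}, 2024. arXiv:2307.02816.

\bibitem{DHM}
V.~Dujmović, H.~Houdrouge, and P.~Morin.
3-Colouring graphs excluding a fixed minor.
arXiv:2607.02159, 2026.

\bibitem{DMNW}
V.~Dujmović, P.~Morin, S.~Norin, and D.~R. Wood.
3-Colouring planar graphs.
Preprint, 2025.

\bibitem{Eppstein}
D.~Eppstein.
Diameter and treewidth in minor-closed graph families.
\emph{Algorithmica}, 27:275--291, 2000.

\bibitem{HW}
K.~Hendrey and D.~R. Wood.
Optimal tree-decompositions with bags of bounded treewidth.
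arXiv:2511.22196, 2025.

\bibitem{KTW}
K.~Kawarabayashi, R.~Thomas, and P.~Wollan.
A new proof of the flat wall theorem.
\emph{J. Combin. Theory Ser. B}, 129:204--238, 2018.

\bibitem{KMRV}
J.~Kleinberg, R.~Motwani, P.~Raghavan, and S.~Venkatasubramanian.
Storage management for evolving databases.
In \emph{Proc. 38th FOCS}, pages 353--362, 1997.

\bibitem{LMST}
N.~Linial, J.~Matoušek, O.~Sheffet, and G.~Tardos.
Graph colouring with no large monochromatic components.
\emph{Combin. Probab. Comput.}, 17(4):577--589, 2008.

\bibitem{LT}
R.~J. Lipton and R.~E. Tarjan.
Applications of a planar separator theorem.
\emph{SIAM J. Comput.}, 9(3):615--627, 1980.

\bibitem{Mader}
W.~Mader.
Homomorphieeigenschaften und mittlere Kantendichte von Graphen.
\emph{Math. Ann.}, 174:265--268, 1967.

\bibitem{RS13}
N.~Robertson and P.~D. Seymour.
Graph minors. XIII. The disjoint paths problem.
\emph{J. Combin. Theory Ser. B}, 63(1):65--110, 1995.

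\end{thebibliography}

\end{document}
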